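\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1.1in,heightrounded]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=4pt}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
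\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\title[Periodic orbits of polynomial automorphisms]{Periodic orbit asymptotics and Artin--Mazur zeta functions for polynomial automorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let \(f\) be a polynomial automorphism of \(\R^2\) with topological
entropy \(h>0\). We prove that, for some \(\eta>0\),
\[
 \#\Fix(f^n)=e^{hn}\sum_{\ell_i\mid n}\ell_i+O(e^{(h-\eta)n}),
\]
where the \(\ell_i\) are the periods of the ergodic maximal measures.
Every periodic point is counted, whatever its multipliers. Nothing is
assumed about the coefficients or the Jacobian, and area-preserving
maps are included. Consequently, the full Artin--Mazur zeta function
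of \(f\) has radius of convergence \(e^{-h}\) and continues
meromorphically to a larger disk. The proof rests on a theorem in
complex dynamics: for every H\'enon map of \(\C^2\), a small Bowen
ball contains only subexponentially many periodic points, counted
with multiplicity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Artin and Mazur \cite{AM} encoded the numbers \(\#\Fix(f^n)\) of a map
in a zeta function, and showed that these numbers grow at most
exponentially for a dense set of smooth maps. For Axiom A
diffeomorphisms the growth rate is the topological entropy and the
zeta function is rational \cite{Bowen,Manning}. Smale \cite{Smale}
and Bowen \cite{Bowen} asked whether these properties are generic.
Kaloshin \cite{Kaloshin} showed that they are not: in Newhouse domains
the number of periodic points generically grows arbitrarily fast.
Such growth also occurs among real-analytic area-preserving maps
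\cite{Asaoka}.

The theory for surfaces has therefore been developed for periodic
points whose Lyapunov exponents lie outside a fixed interval
\([-\chi,\chi]\). Lower bounds are due to Katok \cite{Katok}, Sarig
\cite{Sarig} and Buzzi \cite{BuzziCoding}, and the matching
exponential upper bound to Burguet \cite{Burguet}. Building on the
work of Buzzi, Crovisier and Sarig \cite{BCS,BCSSPR}, Liao and Tong
\cite{LT1,LT} obtained the exact asymptotics. By
\cite[Theorem~1.4]{LT}, if \(f\) is a \(C^\infty\) diffeomorphism of
a closed surface with entropy \(h>0\), and \(0<\chi<h\), then the
number of fixed points of \(f^n\) with both exponents outside
\([-\chi,\chi]\) is
\begin{equation}\label{eq:LT}
 e^{hn}\sum_{\ell_i\mid n}\ell_i+O(e^{(h-\eta)n})
\end{equation}
for some \(\eta>0\). Here \(\ell_1,\ldots,\ell_I\) are the periods of
the finitely many ergodic maximal measures: the \(i\)-th measure is
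isomorphic to the product of a Bernoulli shift and a cycle of length
\(\ell_i\) \cite{BCS}.

The cutoff discards elliptic points, parabolic points, weak sinks and
weak saddles. By the examples above, no theorem about all smooth maps
can restore them. We restore them for all polynomial automorphisms of
positive entropy. This class contains the H\'enon family, with its
Newhouse domains and its elliptic islands.

\subsection{Global asymptotics}

A \emph{H\'enon map} is a composition \(f=f_\nu\circ\cdots\circ f_1\),
where
\[
 f_j(x,y)=(p_j(x)-b_jy,\;x),\qquad b_j\ne0,\quad \deg p_j\geqs2.
\]
Its degree is \(d=\prod\deg p_j\), and its Jacobian is the constant
\(b=\prod b_j\). It is \emph{real} if the coefficients are real.
By Friedland and Milnor \cite{FM}, every polynomial automorphism of
\(\R^2\) or \(\C^2\) with positive entropy is polynomially conjugate
to a H\'enon map over the same field. For real \(f\), let \(K\) be the
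compact set of points of \(\R^2\) with bounded two-sided orbit, and
put
\[
 h=\htop(f|K),\qquad \Fix_\R(f^n)=\{x\in\R^2:f^nx=x\}.
\]

In \(\C^2\), the map \(f^n\) has \(d^n\) fixed points with
multiplicity. Bedford, Lyubich and Smillie \cite{BLS} proved that most
of them are saddles and equidistribute, and de Th\'elin, Dinh and
Kaufmann \cite{DDK} obtained an exponential speed. The exceptional
points in these results are few compared with \(d^n\). When
\(h<\log d\), they could still outnumber all the real saddles.

\begin{theorem}[Periodic orbit asymptotics]\label{thm:real}
For every real H\'enon map \(f\),
\begin{equation}\label{eq:rate}
 \limsup_{n\to\infty}\frac1n\log\max\{1,\#\Fix_\R(f^n)\}=h.
\end{equation}
If \(h>0\), let \(\ell_1,\ldots,\ell_I\) be the periods of the ergodic
maximal measures of \(f|K\). There is \(\eta>0\) such that
\begin{equation}\label{eq:main}
 \#\Fix_\R(f^n)=e^{hn}\sum_{\ell_i\mid n}\ell_i+O(e^{(h-\eta)n}).
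\end{equation}
Both formulas also hold when points are counted with multiplicity.
\end{theorem}

\subsection{Local periodic growth}

The multiplicity \(m_n(p)\) of a fixed point \(p\in\C^2\) of \(f^n\)
is the local degree of \(f^n-\id\) at \(p\). Put
\[
 d_k(x,y)=\max_{0\leqs l\leqs k}|f^lx-f^ly|,\qquad
 B_n(x,r)=\{y\in\C^2:d_n(x,y)<r\}.
\]

\begin{theorem}[Local growth]\label{thm:local}
For every H\'enon map of \(\C^2\),
\[
 \lim_{r\downarrow0}\limsup_{n\to\infty}\frac1n\log\,
 \sup_{x\in\C^2}\sum_{p\in\Fix(f^n)\cap B_n(x,r)}m_n(p)=0.
\]
\end{theorem}

This is Burguet's asymptotic periodic expansiveness. It was proved for
hyperbolic periodic points with an exponent cutoff in \cite{Burguet}
on surfaces, and by Luo, Ma and Yang \cite{LMY} in every dimension.
Those proofs use a quantitative transversality of the graph of \(f^n\)
to the diagonal, which is not available here. Covering an invariant
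set by Bowen balls gives the following consequence.

\begin{corollary}[Multiplicities and entropy]\label{cor:compact}
For every H\'enon map of \(\C^2\) and every compact invariant set
\(X\),
\[
 \limsup_{n\to\infty}\frac1n\log\sum_{p\in\Fix(f^n)\cap X}m_n(p)
 \leqs\htop(f|X).
\]
Moreover, \(\max_p m_n(p)=e^{o(n)}\).
\end{corollary}

\subsection{Dynamical zeta functions}

For a real H\'enon map, the Artin--Mazur zeta function is
\[
 \zeta_f(z)=\exp\Bigl(\sum_{n\geqs1}\frac{\#\Fix_\R(f^n)}n z^n\Bigr).
\]

\begin{theorem}[Meromorphic continuation]\label{thm:zeta}
If \(h=0\), then \(\zeta_f\) is holomorphic in the unit disk. If
\(h>0\), there are \(\eta>0\) and a holomorphic function \(G\) on
\(|z|<e^{-h+\eta}\) such that
\[
 \zeta_f(z)=\frac{\exp G(z)}{\prod_{i=1}^I(1-e^{h\ell_i}z^{\ell_i})}.
\]
In particular, \(\zeta_f\) has radius of convergence \(e^{-h}\), and
the order of its pole at \(e^{-h}\) is the number of ergodic maximal
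measures.
\end{theorem}

\subsection{Proof mechanism}

A small Bowen ball contains few solutions of \(f^nx-x=v\) whose
Jacobian is at least exponentially small. This principle goes back to
Yomdin \cite{YomdinKS} and also underlies \cite{Burguet,LMY}. It
applies to typical \(v\) of size \(e^{-Cn}\), but need not apply to
\(v=0\). We let \(v\) perform a Brownian motion starting next to \(0\),
and we follow every solution. Solutions never collide, so a large
cluster at \(v=0\) would have to spread over exponentially many Bowen
balls. We show that this is impossible.

The sizes of the linearized Bowen ball along the orbit form what we
call the profile. It is governed by plurisubharmonic functions, so the
motion splits into boundedly many stretches with almost constant
profile. During a stretch there are two possibilities. Either the
iterates have small derivatives, which happens in few Bowen balls, or
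each moving part of the orbit is shadowed by the backward orbit of a
point in a fixed complex line.

This leaves a question about planar Brownian motion. Suppose it
descends through a linear number of scales while its backward orbit
stays bounded. The first iterate that magnifies the current scale to
unit size then advances at finite speed. We may assume that \(f^{-1}\)
does not contract volume. Each advance then forces a definite gain in
the logarithmic norm of the derivative between this iterate and a
fixed later one. This quantity is subharmonic, as in Herman's method
\cite{Herman}, and it vanishes when the two iterates meet, which
gives the contradiction. Orthogonality of martingale increments makes
the errors summable, even when \(|b|=1\). Related uses of harmonic
measure and of the Jacobian appear in the stable disconnectedness
theorem of Bedford and Smillie \cite{BS6}.

To pass from Theorem~\ref{thm:local} to \eqref{eq:main}, we show that
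the points discarded in \eqref{eq:LT} occupy exponentially fewer Bowen
balls than \(e^{hn}\). This step adapts the erasure argument of
\cite{LT}, which in turn comes from the neutral blocks of \cite{BCSC}.

\subsection{Organization of the paper}

Section~\ref{sec:reduction} reduces Theorem~\ref{thm:local} to a
confinement estimate. Section~\ref{sec:confinement} derives that
estimate from a statement on complex lines, proved in
Section~\ref{sec:lines}. Section~\ref{sec:global} treats real periodic
points, and Section~\ref{sec:zeta} the zeta function.

\section{Reduction to a confinement estimate}\label{sec:reduction}

We begin with covering lemmas based on polynomial approximation along
orbits. We then introduce the random continuation and deduce
Theorem~\ref{thm:local} from its confinement.

The inverse of a H\'enon map becomes a H\'enon map after exchanging
the coordinates. Passing to the inverse changes neither the
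multiplicities nor the distance \(d_n\) between fixed points of
\(f^n\). We therefore assume \(|b|\leqs1\), and put
\[
 g=f^{-1},\qquad J=|b|^{-1}\geqs1,\qquad F=f^n-\id.
\]
The letter \(C\) denotes constants depending only on \(f\). The letter
\(M\) denotes constants that may also depend on the parameters under
discussion, but not on \(n\). Both may change from line to line. We
always take \(n\) large in terms of the parameters.

Orbits of \(f\) correspond to solutions of
\(y_{j+1}=p_j(y_j)-b_jy_{j-1}\), with periodic coefficients. Reading
this recurrence where \(|y_j|\) is largest gives
\(|f^kx|\leqs C\max\{1,|F(x)|\}\) for \(0\leqs k\leqs n\). In
particular \(F\) is proper, hence a finite branched covering of
\(\C^2\). Fix \(R\) such that \(|f^kx|\leqs R-1\) for
\(0\leqs k\leqs n\) whenever \(|F(x)|\leqs1\). An orbit segment is
\emph{bounded} if it lies in \(\overline B(0,R+1)\). Let
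\(\Lambda\geqs e\) bound the first two derivatives of \(f\) and \(g\)
on \(B(0,R+3)\), and put \(L=\log\Lambda\). On the set
\(\cO=\{x:|F(x)|\leqs\Lambda^{-3n}\}\) we have
\begin{equation}\label{eq:almost}
 |f^{n+k}x-f^kx|\leqs\Lambda^{-2n}\qquad(0\leqs k\leqs n).
\end{equation}
Thus points of \(\cO\) stay in \(\overline B(0,R)\) up to time \(2n\).

A \emph{\((k,r)\)-cell} is a set of \(d_k\)-diameter at most \(r\).
Cells for \(g\) are defined in the same way.

\subsection{Polynomial approximation}

\begin{lemma}[Bounded degree]\label{lem:approx}
Given \(\eta,A>0\), there is \(M\) with the following property. If
\(x,\ldots,f^Nx\) is bounded and \(N\leqs2n\), there are polynomial
maps \(P_0=\id,P_1,\ldots,P_N\) of degree at most \(M\) such that
\[
 |P_l(y)-f^ly|+\|DP_l(y)-Df^l(y)\|\leqs e^{-An}
\]
whenever \(\max_{k<l}|f^ky-f^kx|\leqs e^{-\eta n}\) or
\(\max_{k<l}|P_k(y)-f^kx|\leqs e^{-\eta n}\). The same holds for
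\(g\).
\end{lemma}

\begin{proof}
Put \(m=\lfloor\eta n/2L\rfloor\). For \(j\leqs m\), the map \(f^j\)
sends \(B(f^kx,\Lambda^{-m})\) into \(B(f^{k+j}x,1)\). Let \(T_{k,j}\)
be its Taylor polynomial of degree \(r\) at \(f^kx\). Since
\(\Lambda^{-m}\geqs e^{-\eta n/2}\), Cauchy's estimates show that for
any \(A'\) there is \(r=r(\eta,A')\) for which \(T_{k,j}-f^j\) has
\(C^1\) norm at most \(e^{-A'n}\) on \(B(f^kx,2e^{-\eta n})\). Define
\(P_{pm+j}=T_{pm,j}\circ P_{pm}\) for \(1\leqs j\leqs m\). The number
of factors is bounded in terms of \(\eta\), so the degree is bounded.
Under either hypothesis, induction on \(p\) shows that \(P_{pm}(y)\)
and \(f^{pm}y\) both lie in the balls just described, and that each
composition multiplies the error by at most \(e^{Cn}\). It remains to
take \(A'\) large.
\end{proof}

\begin{lemma}[Nondegenerate solutions]\label{lem:bezout}
Given \(\eta,A>0\), there is \(M\) such that, for \(|v|\leqs1\), an
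\((n,e^{-\eta n})\)-cell contains at most \(M\) points with \(F(x)=v\)
and \(|\det DF(x)|\geqs e^{-An}\).
\end{lemma}

\begin{proof}
Within distance \(\Lambda^{-2n}\) of such a point, the first two
derivatives of \(F\) are at most \(e^{Cn}\). For a large constant
\(A'\), the balls of radius \(e^{-A'n}\) about these points are
therefore disjoint, their union is an \((n,e^{-\eta n/2})\)-cell, and
\(|F-v|\geqs e^{-2A'n}\) on their boundaries. By
Lemma~\ref{lem:approx} and Rouch\'e's theorem, a polynomial map
\(P_n-\id-v\) of bounded degree has an isolated zero in each ball.
Now apply B\'ezout's theorem.
\end{proof}

\subsection{Covering by cells}

Let \(V\) be \(\C^2\), or \(\R^2\) when \(f\) is real. Yomdin's
theorem \cite{Yomdin,Gromov} covers a small Bowen ball by
subexponentially many cubes on which all iterates are \(1\)-Lipschitz;
see also \cite[Lemma~2.3]{LMY}, applied to an iterate of \(f\).
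Subdividing the cubes gives the following statement.

\begin{enumerate}
\item[(Y)] For every \(\eps>0\) there are \(r_0,M>0\) such that, for
all \(k\) and \(0<r\leqs1\), a \((k,r_0)\)-cell in \(V\) containing a
point with bounded orbit up to time \(k\) is covered by
\(Me^{\eps k}r^{-\dim_\R V}\) \((k,r)\)-cells.
\end{enumerate}

We also use the algebraic lemma \cite{Gromov,PW}. For a semialgebraic
family of subsets of a cube there is \(M\) such that each member is
the union of the images of at most \(M\) maps \((0,1)^a\to\R^{a'}\) of
class \(C^1\), with partial derivatives bounded by one.

For a tangent vector \(v\) at \(x\), put
\(\|v\|_{x,k}=\max_{0\leqs l\leqs k}\|Df^l(x)v\|\).

\begin{lemma}[Covering with derivative bounds]\label{lem:cover}
Given \(\eta,A>0\), there is \(M\) with the following properties. Let
\(k\leqs N\leqs2n\) and \(r,\Theta\geqs e^{-An}\). Let \(X\subset V\)
be a \((k,r)\)-cell of points with bounded orbit up to time \(N\).
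\begin{enumerate}
\item Suppose that \(X\) is an \((N,e^{-\eta n})\)-cell, \(j\leqs N\),
and \(\|Df^j(x)v\|\leqs\Theta\|v\|_{x,k}\) for all \(x\in X\) and
\(v\in V\). Then \(f^jX\) is covered by \(M\) sets of diameter at most
\(e^{\eta n}\Theta r\).
\item Suppose that \(1\leqs\Theta\leqs e^{-3\eta n}/r\) and
\(\|v\|_{x,N}\leqs\Theta\|v\|_{x,k}\) for all \(x\in X\) and
\(v\in V\). Then \(X\) is covered by \(M\) \((N,e^{-\eta n})\)-cells.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the approximants \(P_l\) at some \(x_0\in X\), with error
\(e^{-3An}\). Put \(m=\lfloor\eta n/2L\rfloor\), and let \(q\) range
over the multiples of \(m\) in \([0,k]\). Then \(X\) lies in the set
\(S\) of \(y\in V\) such that
\[
 \max_q|P_q(y)-f^qx_0|\leqs2r,\qquad
 \|DP_j(y)v\|\leqs4\Theta\Lambda^m\max_q\|DP_q(y)v\|
 \quad(v\in V).
\]
The map \(y\mapsto((P_q(y)-f^qx_0)/2r)_q\) embeds \(S\) in a cube of
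bounded dimension, as a member of a fixed semialgebraic family. Hence
\(S\) is the union of the images of \(M\) maps \(\vartheta\) from unit
cubes with \(\|D(P_q\circ\vartheta)\|\leqs Mr\). The second condition
gives \(\|D(P_j\circ\vartheta)\|\leqs Me^{\eta n/2}\Theta r\), which
proves (1).

(2) The set \(X\) is a \((k+m,e^{-\eta n})\)-cell. Apply (1) with
\(k+m\) in place of both \(j\) and \(N\). This divides \(X\) into \(M\)
pieces whose images under \(f^{k+m}\) have diameter at most
\(e^{-2\eta n}\). Each piece is thus a \((k+2m,e^{-\eta n})\)-cell.
Repeat until time \(N\) is reached, which takes boundedly many steps.
\end{proof}

\subsection{Random continuation and the confinement estimate}

The critical values of \(F\) lie in an algebraic curve, and Brownian
motion in \(\C^2\) started outside this curve almost surely avoids it.
If \(F(x_0)\) is outside the curve, a Brownian motion \(v_t\) from
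\(F(x_0)\) therefore has a unique continuous lift \(x_t\) from \(x_0\),
with \(F(x_t)=v_t\). We call \(x_t\) a \emph{lifted motion}. It is a
strong Markov process, and \(dx_t=DF(x_t)^{-1}dv_t\). By It\^o's
formula, a smooth plurisubharmonic function of \(x_t\) is a local
submartingale. A holomorphic function of \(x_t\) is a conformal local
martingale, and hence a time-changed planar Brownian motion
\cite[Chapter~V, \S2]{RY}.

\begin{proposition}[Confinement]\label{prop:confinement}
For every \(\eps>0\), every sufficiently small \(r>0\) and all large
\(n\), the following holds. For each \((n,r)\)-cell \(\cC\) there is a
union \(\cS\) of at most \(e^{\eps n}\) \((n,r)\)-cells such that any
lifted motion started in \(\cC\cap\cO\) remains in \(\cS\) until it
leaves \(\cO\), with probability at least \(3/4\).
\end{proposition}

The set \(\cS\) depends on the cell but not on the starting point. The
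proposition is proved in Section~\ref{sec:confinement}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix \(\eps>0\), and choose \(r\) for which
Proposition~\ref{prop:confinement} and (Y) both hold. Suppose that
\(B_n(x,r/4)\) contains \(Z\) fixed points of \(f^n\), counted with
multiplicity. A generic point \(v_0\) close to \(0\) then has \(Z\)
distinct preimages in the cell \(\cC=B_n(x,r/2)\).

Run a Brownian motion from \(v_0\) until it leaves a ball about
\(v_0\) of independent random radius. Choose the law of the radius so
that the endpoint \(v\) is uniform in \(B(v_0,\Lambda^{-3n}/2)\). This
ball has volume comparable to \(\Lambda^{-12n}\). The image under
\(F\) of \(\cO\cap\{|\det DF|<\Lambda^{-7n}\}\) has volume at most
\(C\Lambda^{-14n}\). So, with probability at least \(1/2\), each of
the \(Z\) lifts ends at a point of \(\cS\) where
\(|\det DF|\geqs\Lambda^{-7n}\). The lifts end at distinct solutions
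of \(F=v\). By (Y), \(\cS\cap\cO\) is covered by \(Me^{6\eps n}\)
\((n,e^{-\eps n})\)-cells. Taking expectations and using
Lemma~\ref{lem:bezout}, we obtain \(Z/2\leqs Me^{6\eps n}\).
\end{proof}

\section{Profiles and the confinement estimate}\label{sec:confinement}

We prove Proposition~\ref{prop:confinement} by cutting the lifted
motion into stretches with almost constant profile. On each stretch we
compare it with Brownian motions on complex lines.

\subsection{The profile}

For \(x\in\cO\) and \(0\leqs k\leqs2n\), consider the Hermitian forms
\[
 Q_k(v)=\|Df^k(x)v\|^2,\qquad Q=\sum_{k=0}^{2n}Q_k.
\]
The \emph{profile} of \(x\) is the sequence
\(\rho_k(x)=\tr(Q^{-1}Q_k)^{1/2}\). We have \(\sum_k\rho_k^2=2\) and
\begin{equation}\label{eq:profile}
 Q_k\leqs\rho_k^2Q,\qquad
 \Lambda^{-1}\leqs\rho_{k+1}/\rho_k\leqs\Lambda,\qquad
 \Lambda^{-3n}\leqs\rho_k\leqs2.
\end{equation}
For a nonzero vector \(\xi\) at \(x\), write \(\xi_k=Df^k(x)\xi\).

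\begin{lemma}[Properties of the profile]\label{lem:profile}
\leavevmode
\begin{enumerate}
\item We have \(2\log\rho_k=u_k-u_*\), where \(u_k,u_*\) are smooth
plurisubharmonic functions on \(\C^2\), bounded in modulus by \(Cn\)
on \(\cO\).
\item At each \(x\in\cO\) there is \(\xi\) with
\(\rho_k/n\leqs\|\xi_k\|\leqs\rho_k\) for \(0\leqs k\leqs2n\).
\item For \(\xi\ne0\) and \(0\leqs k\leqs l\leqs2n\),
\[
 \|Df^{l-k}(f^kx)\|=|b|^{l-k}\|Dg^{l-k}(f^lx)\|
 \leqs Cn\max_{k\leqs q\leqs l}
 \frac{\|\xi_k\|\,\|\xi_l\|}{\|\xi_q\|^2}|b|^{q-k}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let \(\lambda_\alpha\) run over the rows of the matrices
\(Df^l(x)\), \(0\leqs l\leqs2n\), and let \(\lambda',\lambda''\) be the
rows of \(Df^k(x)\). Then
\[
 \det Q=\sum_{\alpha<\beta}|\lambda_\alpha\wedge\lambda_\beta|^2,
 \qquad
 \rho_k^2\det Q=\sum_\alpha\bigl(|\lambda_\alpha\wedge\lambda'|^2
                      +|\lambda_\alpha\wedge\lambda''|^2\bigr).
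\]
Both are sums of squared moduli of holomorphic functions, and we take
their logarithms. The bounds follow from \(1\leqs\det Q\leqs e^{Cn}\)
and \eqref{eq:profile}.

(2) If \(\xi\) is uniform on the unit sphere of \(Q\), then
\(\|\xi_k\|<\rho_k/n\) with probability at most \(2/n^2\). Sum over
\(k\).

(3) Use orthonormal frames with first vector along \(\xi_q\). The
matrix of \(Df(f^qx)\) is then triangular. Its diagonal entries have
moduli \(\|\xi_{q+1}\|/\|\xi_q\|\) and
\(|b|\,\|\xi_q\|/\|\xi_{q+1}\|\), and the remaining entry is at most
\(\Lambda\). Multiplying these matrices gives the inequality. The
equality holds because \(\|A\|=|\det A|\,\|A^{-1}\|\) for invertible
\(2\times2\) matrices.
\end{proof}

Call \(x\in\cO\) \emph{\(\theta\)-neutral} if there is \(k\leqs n\)
such that
\[
 |b|^{(l-k)/2}\leqs e^{\theta n}\rho_l(x)\qquad(k\leqs l\leqs k+n).
\]

\begin{lemma}[Neutral points]\label{lem:neutral}
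For \(0<\theta<1\) and \(r>0\), the \(2\theta\)-neutral points are
covered by \(e^{33\theta n}\) \((n,r)\)-cells.
\end{lemma}

\begin{proof}
Fix the index \(k\) in the definition. By
Lemma~\ref{lem:profile}(2) and (3), the point \(y=f^kx\) satisfies
\(\|Df^l(y)\|\leqs e^{5\theta n}\) for \(l\leqs n\). Cover
\(\overline B(0,R)\) by \(Ce^{32\theta n}\) sets of diameter
\(e^{-8\theta n}\). By Lemma~\ref{lem:cover}(2), the points \(y\) in
each set lie in \(M\) \((n,e^{-\theta n})\)-cells. Finally,
\eqref{eq:almost} gives
\(d_n(x,x')\leqs d_n(f^kx,f^kx')+2\Lambda^{-2n}\) on \(\cO\).
\end{proof}

\subsection{Shadowing by a line}

Derivative bounds along a real path do not control nearby complex
orbits in general. They do when the path is close to a complex line
along which the expansion takes place.

\begin{lemma}[Shadowing]\label{lem:shadow}
For every \(\omega>0\) there is \(\kappa>0\) with the following
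property. Let \(N\leqs2n\), and let \(E\) be a compact path whose
points stay in \(\overline B(0,R)\) under \(g^l\), \(l\leqs N\). Let
\(W\) be a complex line with unit direction \(\ee\) and orthogonal
projection \(\pi\). Suppose that \(s,\Gamma_l>0\) satisfy
\(s\Gamma_l\leqs2\), that \(\diam E\geqs se^{-\omega n/4}\), and that
for \(x\in E\) and \(l\leqs N\),
\[
 |x-\pi x|\leqs se^{-\omega n},\qquad
 e^{-\kappa n}\Gamma_l\leqs\|Dg^l(x)\ee\|
 \leqs\|Dg^l(x)\|\leqs e^{\kappa n}\Gamma_l.
\]
Then \(|g^lx-g^l\pi x|\leqs e^{-\omega n/2}\) for \(x\in E\) and
\(l\leqs N\).
\end{lemma}

\begin{proof}
Fix \(x\in E\). Put \(w=\pi x\), \(\varrho=se^{-\omega n/4}/10\) and
\(B=B(w,3\varrho)\). It suffices to prove, by induction on \(k\), that
\begin{equation}\label{eq:ball}
 \|Dg^k\|\leqs e^{\omega n/8}\Gamma_k\quad\text{on }B.
\end{equation}
The case \(k=0\) is clear. Assume the bound for all smaller indices.
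Then \(\diam g^lB\leqs2e^{-\omega n/8}\) for \(l<k\). By
Lemma~\ref{lem:approx}, for \(l\leqs k\) the matrix \(Dg^l\) agrees on
\(B\) with a polynomial of degree at most \(M_0=M_0(\omega)\), up to an
error \(\Lambda^{-4n}\), which is negligible compared with
\(\Gamma_l\). We take \(\kappa<\omega/(100M_0+100)\). Since
\(\Gamma_{k-1}\leqs\Lambda e^{2\kappa n}\Gamma_k\), we also have the
weaker bound \(\|Dg^l\|\leqs e^{\omega n/6}\Gamma_l\) on \(B\) for all
\(l\leqs k\).

\emph{(1) Bounds on the line.}
By Cauchy's estimate,
\(\|Dg^l(y)-Dg^l(\pi y)\|\leqs e^{-\omega n/2}\Gamma_l\) for
\(y\in E\cap B(w,2\varrho)\). Project a subpath of \(E\) that joins
\(x\) to the sphere of radius \(\varrho\) about \(x\). This gives a
continuum in \(W\), of diameter at least \(\varrho/2\), on which
\(\|Dg^l\|\leqs2e^{\kappa n}\Gamma_l\). It contains \(M_0+1\) points
with mutual distances at least \(\varrho/(2M_0)\). Lagrange
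interpolation gives \(\|Dg^l\|\leqs Me^{\kappa n}\Gamma_l\) on
\(W\cap B\). Moreover,
\(\|Dg^l(w)\ee\|\geqs e^{-\kappa n}\Gamma_l/2\).

For \(|\zeta|\leqs1\), put
\(\gamma_l(\zeta)=g^l(w+\varrho e^{-3\kappa n}\zeta\ee)\). Let
\(t_l=\gamma_l'(0)\) and \(s_l=\|t_l\|\). The preceding bounds,
Cauchy's estimate and the inequality \(J^l\leqs\|Dg^l(x)\|^2\) give
\begin{equation}\label{eq:curves}
 \|\gamma_l'-t_l\|\leqs s_l/n^2,\quad
 s_l\leqs M\varrho e^{-2\kappa n}\Gamma_l\leqs n^{-2},\quad
 J^ls_0^2\leqs4e^{4\kappa n}s_l^2.
\end{equation}

\emph{(2) A small ball.}
Let \(|y-w|\leqs s_0e^{-5\kappa n}=\varrho e^{-8\kappa n}\). We write
inductively \(g^ly=\gamma_l(\zeta_l)+h_l\), with \(h_l\perp t_l\). By
\eqref{eq:curves}, this can be continued as long as \(|\zeta_l|\) and
\(|h_l|/s_l\) are small. With \(A=Dg(\gamma_l(0))\), we have
\(At_l=t_{l+1}\) and
\[
 g^{l+1}y=\gamma_{l+1}(\zeta_l)+Ah_l+O(|h_l|/n^2).
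\]
Hence \(|\zeta_{l+1}-\zeta_l|\leqs C|h_l|/s_l\) and
\[
 h_{l+1}=Ah_l-(\zeta_{l+1}-\zeta_l)t_{l+1}+O(|h_l|/n^2).
\]
Taking the wedge product with \(t_{l+1}\) yields
\(s_{l+1}|h_{l+1}|\leqs J(1+C/n^2)s_l|h_l|\). Therefore
\[
 \frac{|h_l|}{s_l}\leqs\frac{2J^ls_0|h_0|}{s_l^2}\leqs8e^{-\kappa n},
 \qquad |\zeta_l|\leqs Cne^{-\kappa n}.
\]
The induction thus reaches \(l=k\), and \(|g^ky-g^kw|\leqs2s_k\).

\emph{(3) The whole ball.}
Cauchy's estimate now gives \(\|Dg^k\|\leqs Me^{6\kappa n}\Gamma_k\)
on \(B(w,\varrho e^{-8\kappa n}/2)\). From this ball to \(B\), a
polynomial of degree \(M_0\) grows by a factor of at most
\((6e^{8\kappa n})^{M_0}\). Our choice of \(\kappa\) gives
\eqref{eq:ball}.
\end{proof}

\subsection{The estimate on lines}

For a complex line \(W\) and \(N\leqs2n\), let \(\cD\) be the set of
\(w\in W\) for which \(w,gw,\ldots,g^Nw\) is bounded.

\begin{proposition}[Confinement on a line]\label{prop:line}
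Given \(\eps,\eta,r>0\), the following holds for all large \(n\),
uniformly in \(W\) and \(N\). For each \((N,e^{-\eta n})\)-cell
\(\cC'\subset\cD\) for \(g\), there is a union \(\cS'\) of at most
\(e^{\eps n}\) \((N,r)\)-cells for \(g\) such that Brownian motion on
\(W\), started at any point of \(\cC'\), remains in \(\cS'\) until it
leaves \(\cD\), with probability at least \(1-\eps\).
\end{proposition}

We prove this in Section~\ref{sec:lines}.

\subsection{Stretches with constant profile}

For \(x_*\in\cO\) and \(\kappa>0\), put
\[
 \cU(x_*)=\{x\in\cO:|\log\rho_k(x)-\log\rho_k(x_*)|\leqs\kappa n
           \text{ for }0\leqs k\leqs2n\}.
\]

\begin{lemma}[One stretch]\label{lem:stretch}
For every \(0<\theta<1\) there is \(0<\kappa<\theta\) such that the
following holds for every \(\eps>0\), every sufficiently small \(r\)
and all large \(n\). Suppose that \(x_*\) is not \(\theta\)-neutral,
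and let \(\cC\) be an \((n,r)\)-cell. There is a union \(\cS\) of at
most \(e^{\eps n}\) \((n,r)\)-cells such that any lifted motion started
in \(\cC\cap\cU(x_*)\) remains in \(\cS\) until it leaves
\(\cU(x_*)\), with probability at least \(1-\eps\).
\end{lemma}

\begin{proof}
Put \(q_0=\lceil100L/\theta\rceil\) and \(\omega=\theta/(2q_0)\).
Choose \(\kappa<\omega/100\) so that Lemma~\ref{lem:shadow} holds with
\(5\kappa\). Write \(\rho_k=\rho_k(x_*)\) and \(\cU=\cU(x_*)\).

Let \(\eps'>0\) be small in terms of \(\eps\) and \(\theta\), and fix
\(0<\eta<\min\{\eps',\omega/2\}\). By \eqref{eq:almost} and (Y), for
small \(r\) the set \(\cC\cap\cU\) is covered by \(Me^{6\eps'n}\)
\((2n,e^{-\eta n})\)-cells. It suffices to treat each of them. We
therefore assume that \(\cC\subset\cU\) is such a cell, and we fix a
point \(\bar x\in\cC\). Stop the lifted motion when it leaves \(\cU\),
and put \(X_k(t)=f^kx_t\).

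\emph{(1) Oscillation.}
The \(X_k\) are bounded martingales, so the sum of their expected
quadratic variations is at most \(Cn\). By \eqref{eq:profile},
\(d\langle X_k\rangle\leqs e^{2\kappa n}\rho_k^2\sum_ld\langle X_l\rangle\).
Doob's inequality shows that, with probability \(1-o(1)\),
\begin{equation}\label{eq:osc}
 |X_k(t)-X_k(0)|\leqs e^{2\kappa n}\rho_k\qquad
 \text{for all }t\text{ and all }k\leqs2n.
\end{equation}
Call \(k\leqs n\) \emph{large} if \(\rho_k>e^{-\theta n/4}\). At every
other index, the right side of \eqref{eq:osc} is exponentially small.

\emph{(2) A window after each large index.}
Put \(\beta_l=\log(|b|^{l/2}/\rho_l)\), so that
\(|\beta_{l+1}-\beta_l|\leqs2L\). Let \(k\) be large. The quantity
\(\beta_l-\frac k2\log|b|\) is less than \(\theta n/4\) at \(l=k\).
Since \(x_*\) is not neutral, it exceeds \(\theta n\) at some
\(l\in[k,k+n]\). Consider its first passage times above the levels
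\(\theta n/2+p\omega n\), for \(0\leqs p\leqs q_0\). Two consecutive
ones, \(i<j\), satisfy \(j-i\leqs n/q_0\). Then
\begin{equation}\label{eq:window}
 \begin{gathered}
 \max_{k\leqs l\leqs i}\beta_l=\beta_i,\qquad
 \beta_j-\beta_i\geqs\omega n-2L,\qquad
 i-k\geqs\theta n/8L,\\
 \rho_j\leqs e^{-\theta n/2},\qquad
 \Lambda^{j-i}\leqs e^{\theta n/100}.
 \end{gathered}
\end{equation}
Proceeding from left to right, we cover the large indices by at most
\(1+8L/\theta\) such intervals \([k,i]\). Fix one of them.

For \(x\in\cU\), let \(\xi\) be given by Lemma~\ref{lem:profile}(2).
Each ratio \(\|\xi_l\|/\|\xi_{l'}\|\) equals \(\rho_l/\rho_{l'}\) up to
a factor \(e^{3\kappa n}\). Lemma~\ref{lem:profile}(3) and the first
relation in \eqref{eq:window} give
\begin{equation}\label{eq:backward}
 \|Dg^{i-l}(f^ix)\|\leqs e^{5\kappa n}\rho_l/\rho_i
 \qquad(k\leqs l\leqs i).
\end{equation}

\emph{(3) The line.}
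By Lemma~\ref{lem:cover}(1), \(\cC\) is the union of \(M\) pieces whose
images under \(f^j\) have diameter at most \(e^{2\kappa n}\rho_j\).
Suppose that the motion starts in a given piece, and fix a point \(c\)
in the image of that piece. On the event \eqref{eq:osc}, \(X_j(t)\)
stays in the ball \(B=B(c,e^{3\kappa n}\rho_j)\).

Put \(G=g^{j-i}\). Applying \(DG(c)\) to the vector \(\xi_j\) at \(c\)
shows that its larger singular value is at least
\(e^{-3\kappa n}\rho_i/\rho_j\). The smaller one is therefore at most
\[
 e^{3\kappa n}|b|^{i-j}\frac{\rho_j}{\rho_i}
 =e^{3\kappa n-2(\beta_j-\beta_i)}\frac{\rho_i}{\rho_j}.
\]
On \(B\), Cauchy's estimate and \eqref{eq:window} give
\[
 \|DG-DG(c)\|\leqs C\Lambda^{2(j-i)}e^{3\kappa n}\rho_j
 \leqs e^{-\theta n/3}\leqs e^{-2\omega n}\rho_i/\rho_j.
\]
Let \(\ee\) be the unit direction of the major axis of the image of
the unit ball under \(DG(c)\), and let \(W=G(c)+\C\ee\). On \(B\), the
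component of \(DG\) orthogonal to \(\ee\) has norm at most
\(e^{(4\kappa-2\omega)n}\rho_i/\rho_j\). On the event \eqref{eq:osc},
it follows that \(X_i(t)\) is within \(e^{-\omega n}\rho_i\) of \(W\).
It also follows that, at \(x_t\), the unit vector
\(\xi_i/\|\xi_i\|\) is within \(e^{-\omega n}\) of \(\C\ee\). Together
with \eqref{eq:backward}, this gives
\begin{equation}\label{eq:along}
 \|Dg^{i-l}(X_i(t))\ee\|\geqs e^{-5\kappa n}\rho_l/\rho_i
 \qquad(k\leqs l\leqs i).
\end{equation}

\emph{(4) Confinement of the interval.}
Let \(T\) be the first time at which
\(|X_i(t)-X_i(0)|=e^{-\omega n/4}\rho_i\), with \(T=\infty\) if this
never occurs. Then
\(\E\langle X_i\rangle_T\leqs e^{-\omega n/2}\rho_i^2\). By
\eqref{eq:backward} and Doob's inequality, with probability
\(1-o(1)\) we have \(|X_l(t)-X_l(0)|\leqs e^{-\omega n/8}\) for
\(t\leqs T\) and \(k\leqs l\leqs i\). On the event \(T=\infty\), the
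orbit segment on \([k,i]\) thus stays exponentially close to that of
\(\bar x\).

Suppose instead that \(T<\infty\) and that \eqref{eq:osc} holds. By
\eqref{eq:backward} and \eqref{eq:along}, Lemma~\ref{lem:shadow}
applies to the whole path of \(X_i\), with \(N=i-k\), \(s=\rho_i\) and
\(\Gamma_l=\rho_{i-l}/\rho_i\). The projection \(w_t\) of \(X_i(t)\) to
\(W\) then satisfies
\[
 |g^lw_t-X_{i-l}(t)|\leqs e^{-\omega n/2}\qquad(l\leqs N).
\]
In particular, \(w_t\) never leaves \(\cD\), and it starts in
\[
 \cC'=\{w\in\cD:|g^lw-f^{i-l}\bar x|\leqs2e^{-\eta n}
                \text{ for }l\leqs N\}.
\]
The line \(W\) is not random, so \(w_t\) is a time-changed Brownian
motion. Apply Proposition~\ref{prop:line} to \(\cC'\), with parameters
\(\eps'\), \(\eta/2\) and \(r/2\).

Combining the two cases and all \(M\) pieces, we find
\(Me^{\eps'n}\) sets of orbit segments on \([k,i]\), each of diameter
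at most \(r\). Their union contains \((X_l(t))_{k\leqs l\leqs i}\) for
all \(t\), with probability at least \(1-2\eps'\). The number of
intervals is bounded in terms of \(\theta\), and step (1) controls the
indices outside them. For small \(\eps'\), this proves the lemma.
\end{proof}

\subsection{Proof of the confinement estimate}

\begin{proof}[Proof of Proposition~\ref{prop:confinement}]
We may assume \(\eps<1\). Put \(\theta=\eps/70\), and take \(\kappa\)
from Lemma~\ref{lem:stretch}. By \eqref{eq:profile}, there is a set of
at most \(M\) reference points such that each \(x\in\cO\) satisfies
\(\max_k|\log\rho_k(x)-\log\rho_k(x_*)|\leqs\kappa n/2\) for one of
them. Cut the lifted motion into stretches as follows. At the start of
a stretch choose such a reference point \(x_*\), and continue until
the motion leaves \(\cU(x_*)\). Stop for good when it leaves \(\cO\).

During each stretch but the last, some \(\log\rho_k\) changes by at
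least \(\kappa n/2\). By \eqref{eq:profile}, it changes by at least
\(\kappa n/4\) for some multiple \(k\) of
\(\lfloor\kappa n/8L\rfloor\). Thus one of \(C/\kappa\) fixed
functions \(u_k,u_*\) changes by at least \(\kappa n/4\). After adding
\(Cn\), each of these functions gives a submartingale \(Y\) with values
in \([0,2Cn]\). Along any increasing sequence of stopping times,
\[
 \E\sum_p(Y_{p+1}-Y_p)^2\leqs\E\sum_p(Y_{p+1}^2-Y_p^2)\leqs(2Cn)^2.
\]
The expected number of stretches is therefore at most
\(C\kappa^{-3}\). Choose \(N_0=N_0(\kappa)\) so that there are at most
\(N_0\) stretches with probability at least \(7/8\).

Apply Lemma~\ref{lem:stretch} with error \(\eps_1=\eps/(8N_0)\). The
\emph{successors} of an \((n,r)\)-cell are the cells supplied by that
lemma for the various reference points that are not
\(\theta\)-neutral. There are at most \(Me^{\eps_1n}\) of them. If
\(x_*\) is \(\theta\)-neutral, every point of \(\cU(x_*)\) is
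\(2\theta\)-neutral.

Start with \(\cC\) and the cells of Lemma~\ref{lem:neutral}, and let
\(\cS\) be the union of these cells and of their successors up to
generation \(N_0\). It consists of at most
\(Me^{(33\theta+N_0\eps_1)n}\leqs e^{\eps n}\) cells. By the strong
Markov property, the motion remains in \(\cS\) with probability at
least \(7/8-N_0\eps_1\geqs3/4\).
\end{proof}

\section{Proof of the estimate on lines}\label{sec:lines}

Fix \(W\), \(N\) and \(\cD\) as in Proposition~\ref{prop:line}.
Identify \(W\) isometrically with \(\C\), and write
\(\xi_k=(g^k|_W)'\). For \(k\leqs N\), put
\[
 \Omega_k=\{w\in W:|g^lw|<R+2\text{ for }0\leqs l\leqs k\},\qquad
 \delta_k(w)=\dist(w,W\setminus\Omega_k),
\]
and let \(\delta=\delta_N\). On \(\cD\) we have \(\delta_0\geqs1\) and
\(\Lambda^{-N}\leqs\delta\leqs R+2\). Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
 \|\xi_k\|\leqs(R+2)/\delta_k\quad\text{on }\Omega_k.
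\end{equation}
By the maximum principle, the components of \(\Omega_N\) are simply
connected. Beurling's estimate \cite[Chapter~3]{Lawler} therefore
applies: Brownian motion from \(w\in\Omega_N\) reaches distance
\(a\delta(w)\) from \(w\) before leaving \(\Omega_N\) with probability
at most \(Ca^{-1/2}\).

\begin{proposition}[Descent through scales]\label{prop:scales}
Let \(w_t\) be a Brownian motion from \(w_0\in\cD\), and let \(\tau\)
be its exit time from \(\cD\). For every \(\eps>0\) and all large
\(n\), uniformly in \(W\), \(N\) and \(w_0\),
\[
 \mathbb P\Bigl(\min_{t\leqs\tau}\delta(w_t)<e^{-\eps n}\delta(w_0)\Bigr)
 \leqs\eps.
\]
\end{proposition}

\subsection{Sampling the path}

Let \(H\) be a large integer. The constants \(C\) below do not depend
on \(H\). We run \(w_t\) until it leaves \(\Omega_N\), and write
\(\cF_T\) for its past at a stopping time \(T\).

Put \(\varrho_s=e^{-sH}\delta(w_0)\). Let \(T_s\) be the first time at
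which \(\delta(w_t)=\varrho_s\), and put \(z_s=w_{T_s}\). Let \(T_s'\)
be the next time at which \(|w_t-z_s|=\varrho_s/4\), and put
\(y_s=w_{T_s'}\). Given \(\cF_{T_s}\), the point \(y_s\) is uniform on
a circle about \(z_s\). Let \(S\) be the largest \(s\) with
\(T_s\leqs\tau\). Then \(z_s\in\cD\) for \(s\leqs S\), so
\begin{equation}\label{eq:trivial}
 HS\leqs Cn.
\end{equation}
Our aim is to improve this to \(H\,\E S\leqs Cn/H+O_H(1)\).

From now on \(s\geqs2\), and all sums over \(s\) start at \(2\). For
\(s\leqs S\), define the \emph{front}
\[
 k_s=\max\{k:\delta_k(z_s)\geqs e^H\varrho_s\}.
\]
It exists because \(e^H\varrho_s\leqs1\), and it satisfies \(k_s<N\).
With \(C_0=2(R+2)\), put
\[
 \sigma_{k,s}=\frac{\varrho_s\|\xi_k(y_s)\|}{C_0},\qquad
 a_s=-\log\sigma_{k_s,s},\qquad
 E_s=\log^+\frac{\|\xi_{k_s}(y_{s+1})\|}{\|\xi_{k_s}(y_s)\|}.
\]
By \eqref{eq:cauchy}, \(0<\sigma_{k,s}\leqs1\). The definitions give
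\begin{equation}\label{eq:gain}
 -\log\sigma_{k_s,s+1}\geqs a_s+H-E_s.
\end{equation}
For \(s<S\), let \(\Theta_s=|k_{s+1}-k_s|+a_s+a_{s+1}\).

\begin{lemma}[Motion of the front]\label{lem:front}
\leavevmode
\begin{enumerate}
\item For each \(k\), the expected number of \(s<S\) with
\(k_{s+1}<k\leqs k_s\) is at most \(Ce^{-H/2}\). The expected number
with \(k_s<k\leqs k_{s+1}\) is at most \(C\).
\item We have \(\E\sum_{s<S}\Theta_s\leqs Cn\) and
\(\E\sum_{s<S}E_s\leqs Cn/H\).
\item For each \(i\leqs N\), we have
\(\E\sum_{s\leqs S}\sigma_{i,s}^2\leqs C\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that \(k_s\geqs k\). With conditional probability at least
\(1-Ce^{-H/2}\), the rest of the path stays within \(e^H\varrho_s/2\)
of \(z_s\). In that case
\(\delta_k(z_{s'})\geqs e^H\varrho_s/2\geqs e^H\varrho_{s'}\) for all
\(s'>s\), so the front never falls below \(k\) again. Apply this each
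time the front arrives in \([k,N)\), and sum a geometric series.

(2) Set \(k_{S+1}=N\). Part (1) gives
\begin{equation}\label{eq:variation}
 \E\sum_{s\leqs S}|k_{s+1}-k_s|\leqs Cn.
\end{equation}
Condition on \(\cF_{T_s}\), with \(s\leqs S\). Put
\[
 \varphi=\log(\varrho_s\|\xi_{k_s}\|/C_0),\qquad
 \varphi^*(t)=\max\{\varphi(w):|w-z_s|\leqs e^t\varrho_s/8\},
\]
and let \(\bar a_s=-\varphi^*(0)\). The function \(\varphi\) is
subharmonic, so \(\varphi^*\) is convex and nondecreasing. By
\eqref{eq:cauchy}, \(\varphi^*(H)\leqs0\). Hence \(\bar a_s\geqs0\) and
\begin{equation}\label{eq:convex}
 \varphi^*(t)\leqs-\bar a_s+t\bar a_s/H\qquad(0\leqs t\leqs H).
\end{equation}

On the disk of radius \(\varrho_s/4\) about \(z_s\), the function
\(\varphi^*(\log2)-\varphi\) is nonnegative and superharmonic. It is at
most \(\bar a_s/H\) at some point of the concentric disk of half the
radius. The Poisson kernel at that point is at least \(1/3\), so the
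boundary mean is at most \(3\bar a_s/H\). Thus
\begin{equation}\label{eq:typical}
 \E[(a_s-\bar a_s)^+\mid\cF_{T_s}]\leqs3\bar a_s/H.
\end{equation}

Next, \(t=\log^+(8|y_{s+1}-z_s|/\varrho_s)\) exceeds any given \(u\)
with probability at most \(Ce^{-u/2}\). If \(t\leqs H\), we bound
\(\varphi(y_{s+1})\) by \eqref{eq:convex}. Otherwise we use
\(\varphi(y_{s+1})\leqs H\), which follows from
\(\sigma_{k_s,s+1}\leqs1\). Together with \eqref{eq:typical}, this
gives
\begin{equation}\label{eq:error}
 \E[E_s\mid\cF_{T_s}]\leqs C\bar a_s/H+Ce^{-H/2}(\bar a_s+H)
 \leqs C(\bar a_s/H+1).
\end{equation}

It remains to bound \(\bar a_s\). Let \(\Delta\) be the disk of radius
\(e^{H/2}\varrho_s/8\) about \(z_s\). By \eqref{eq:convex},
\(\diam g^{k_s}\Delta\leqs Ce^{(H-\bar a_s)/2}\). Put
\(l=\lfloor(\bar a_s-H-C')/2L\rfloor\), with \(C'\) a large constant,
and suppose that \(l>0\). Since \(z_s\in\cD\), we have
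\(\Delta\subset\Omega_{\min\{N,k_s+l\}}\). The radius of \(\Delta\)
exceeds \(\delta(z_s)\), so \(k_s+l<N\). With probability at least
\(1/2\), the rest of the path stays within \(e^{H/2}\varrho_s/16\) of
\(z_s\). This radius is at least \(e^H\varrho_{s+1}\), so in that case
\(k_{s+1}\geqs k_s+l\). Consequently,
\[
 \bar a_s\leqs C\,\E[\,|k_{s+1}-k_s|\mid\cF_{T_s}]+CH.
\]
By \eqref{eq:trivial} and \eqref{eq:variation},
\(\E\sum_{s\leqs S}\bar a_s\leqs Cn\). Both assertions now follow from
\eqref{eq:trivial}, \eqref{eq:variation}, \eqref{eq:typical} and
\eqref{eq:error}.

(3) Let \(T_s''\) be the first time after \(T_s'\) at which
\(|w_t-y_s|=\varrho_s/4\). The intervals \([T_s',T_s'']\) are disjoint,
because \(T_s''<T_{s+1}\). Parseval's formula gives
\[
 \E\bigl[\,|g^iw_{T_s''}-g^iy_s|^2\mid\cF_{T_s'}\bigr]
 \geqs(\varrho_s/4)^2\|\xi_i(y_s)\|^2.
\]
The martingale \(g^iw_t\) is bounded by \(R+2\), and its increments
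are orthogonal. Summing over \(s\) proves (3).
\end{proof}

\subsection{A subharmonic potential}

For \(k\leqs i\leqs N\), define the subharmonic function
\[
 \psi_{k,i}(w)=\log\|Dg^{i-k}(g^kw)\|-(i-k)\log J.
\]
We have \(\psi_{i,i}=0\), and
\(|\psi_{k,i}-\psi_{k',i}|\leqs C|k-k'|\) on \(\Omega_N\). The next
lemma is the only place in this section where \(J\geqs1\) is used.

\begin{lemma}[Moving the initial index]\label{lem:potential}
Fix \(s\) and \(i\). Put \(\sigma_k=\sigma_{k,s}\) and
\(U_k=e^{\psi_{k,i}(y_s)}/\sigma_k\). For \(k,k'\leqs i\),
\[
 U_k\geqs1/\sigma_i\geqs1,\qquad
 |\log U_k-\log U_{k'}|
 \leqs2\Lambda^{2|k-k'|}\sigma_i^2/\sigma_{k'}^2.
\]
\end{lemma}

\begin{proof}
The map induced by \(Dg^{i-k}\) on the quotient by \(\xi_k\) has norm
\(J^{i-k}\sigma_k/\sigma_i\). This gives the first inequality.

Suppose that \(k\leqs k'\). Put \(A=Dg^{i-k'}(g^{k'}y_s)\) and
\(B=Dg^{k'-k}(g^ky_s)\). Let \(\Pi\) be the orthogonal projection onto
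\(\C\xi_{k'}\), so that \(\|A\Pi\|=\sigma_i/\sigma_{k'}\). The map
\((1-\Pi)B\) has rank one and norm
\(\lambda=J^{k'-k}\sigma_k/\sigma_{k'}\leqs\|B\|\). Hence
\(\|A(1-\Pi)B\|=\lambda\|A(1-\Pi)\|\), and
\[
 \bigl|\,\|AB\|-\lambda\|A\|\,\bigr|
 \leqs\|A\Pi\|(\|B\|+\lambda)
 \leqs2\Lambda^{k'-k}\sigma_i/\sigma_{k'}.
\]
Divide by \(\sigma_kJ^{i-k}\) and use \(J\geqs1\). We obtain
\[
 |U_k-U_{k'}|\leqs
 \frac{2\Lambda^{|k-k'|}\sigma_i}{\sigma_k\sigma_{k'}}.
\]
This bound is symmetric in \(k\) and \(k'\). The result follows from
\(U_k,U_{k'}\geqs1/\sigma_i\) and
\(\sigma_k\geqs\Lambda^{-|k-k'|}\sigma_{k'}\).
\end{proof}

\subsection{Proof of the scale estimate}

\begin{proof}[Proof of Proposition~\ref{prop:scales}]
\emph{(1) Choice of a window length.}
Define \(A_1=H\), \(m_p=\lceil H\Lambda^{4A_p}\rceil\) and
\(A_{p+1}=Hm_p\), for \(1\leqs p\leqs H\). The ranges
\((A_p,A_{p+1}]\) are disjoint. By Lemma~\ref{lem:front}(2), one of
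the pairs \((A,m)=(A_p,m_p)\) satisfies
\begin{equation}\label{eq:medium}
 \E\sum_{s<S}\Theta_s\mathbf 1_{\{A<\Theta_s\leqs Hm\}}\leqs Cn/H.
\end{equation}
Both \(A\) and \(m\) are bounded in terms of \(H\). Let \(i_s\) be the
smaller of \(N\) and the least multiple of \(m\) exceeding \(k_s\).
It takes at most \(\bar n=1+2n/m\) values.

\emph{(2) The submartingale inequality.}
Put \(\Phi_s=\psi_{k_s,i_s}(y_s)+\min\{a_s,A\}\), so that
\(|\Phi_s|\leqs Cm\). For \(s<S\), write
\[
 \Phi_{s+1}-\Phi_s=I_s+Y_s,\qquad
 I_s=\psi_{k_s,i_s}(y_{s+1})-\psi_{k_s,i_s}(y_s).
\]
We define \(I_S\) by the same formula; it satisfies
\(|I_S|\leqs Cm\). The event \(\{s\leqs S\}\) and the indices
\(k_s,i_s\) are determined at time \(T_s\). Subharmonicity therefore
gives \(\E\sum_{s\leqs S}I_s\geqs0\), and so
\begin{equation}\label{eq:upper}
 \E\sum_{s<S}Y_s\leqs Cm.
\end{equation}

\emph{(3) Lower bounds.}
We divide the steps \(s<S\) into three kinds.

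Suppose first that \(\Theta_s\leqs A\) and \(i_{s+1}=i_s\). With
\(U_k\) evaluated at \(y_{s+1}\) and \(i=i_s\), we have
\[
 Y_s=\log U_{k_{s+1}}-\log U_{k_s}-\log\sigma_{k_s,s+1}-a_s.
\]
By \eqref{eq:gain} and Lemma~\ref{lem:potential},
\[
 H-Y_s\leqs E_s+2\Lambda^{4A}\sigma_{i_s,s+1}^2.
\]
By Lemma~\ref{lem:front}(2) and (3), these steps contribute at most
\(Cn/H+C\Lambda^{4A}\bar n\) to \(\E\sum(H-Y_s)\).

Suppose next that \(i_{s+1}<i_s\) or \(\Theta_s>Hm\). Here we use
\(H-Y_s\leqs Cm\). By Lemma~\ref{lem:front}(1) and (2), the expected
number of these steps is at most \(Ce^{-H/2}\bar n+Cn/(Hm)\).

For the remaining steps we claim that \(Y_s\geqs-C\Theta_s\). If
\(i_{s+1}=i_s\), this follows from the Lipschitz bound for \(\psi\).
If \(i_{s+1}>i_s\), then \(k_{s+1}\geqs i_s\), so
\(\psi_{k_s,i_s}\leqs C(k_{s+1}-k_s)\). Also,
\(\psi_{k_{s+1},i_{s+1}}(y_{s+1})\geqs-a_{s+1}\) by
Lemma~\ref{lem:potential}. This proves the claim. Those remaining
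steps with \(\Theta_s>A\) contribute at most \(Cn/H\), by
\eqref{eq:medium} and \(A\geqs H\). Those with \(\Theta_s\leqs A\)
have \(i_{s+1}>i_s\), and by Lemma~\ref{lem:front}(1) they contribute
at most \(CA\bar n\).

Since \(m\geqs H\Lambda^{4A}\), the three kinds together give
\[
 \E\sum_{s<S}(H-Y_s)\leqs Cn/H+O_H(1).
\]
With \eqref{eq:upper}, we obtain \(H\,\E(S+1)\leqs Cn/H+O_H(1)\). On
the event in the statement, \(H(S+1)\geqs\eps n\). Choose \(H\) with
\(C/H<\eps^2/2\), and apply Markov's inequality.
\end{proof}

\subsection{Counting cells}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
Fix \(x\in\cC'\). Let \(P_k\) be the approximants of \(g^k\) at \(x\)
given by Lemma~\ref{lem:approx}, with parameters \(\eta/2\) and
\(A=\eta\). Consider the coordinates of \(P_k-g^kx\), \(k\leqs N\), as
polynomials on \(W\). Let \(\Sigma\) be the set of roots of those that
are not identically zero. Then \(1\leqs\#\Sigma\leqs Mn\).

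Let \(w_0\in\cC'\). These polynomials have modulus at most
\(2e^{-\eta n}\) at \(w_0\). Factoring them shows that they have
modulus at most \(2^{M+1}e^{-\eta n}\) on the disk of radius
\(\dist(w_0,\Sigma)\) about \(w_0\). By Lemma~\ref{lem:approx}, that
disk lies in \(\Omega_N\). Thus
\(\dist(w_0,\Sigma)\leqs\delta(w_0)\).

Put \(\eps'=\eps/5\). By Proposition~\ref{prop:scales} and Beurling's
estimate, with probability at least \(1-\eps\) the path from \(w_0\)
remains, until it leaves \(\cD\), in a set of the form
\[
 \{w:|w-\zeta|\leqs4e^{\eps'n}\varrho,\
     \delta(w)\geqs e^{-\eps'n}\varrho\}.
\]
Here \(\zeta\in\Sigma\), and \(\varrho\) is the power of two with
\(\varrho\leqs\delta(w_0)<2\varrho\). There are at most \(Mn^2\) such
sets. By \eqref{eq:cauchy}, each is covered by \(Me^{4\eps'n}\) disks
that are \((N,r)\)-cells for \(g\).
\end{proof}

This completes the proof of Theorem~\ref{thm:local}.

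\section{Global periodic counts}\label{sec:global}

Let \(f\) now be real, still with \(|b|\leqs1\). We show that the
points omitted from \eqref{eq:LT} have a smaller growth rate. We then
place \(f|K\) on a closed surface, so that \eqref{eq:LT} applies.

\subsection{An entropy gap for weak periodic points}

\begin{proposition}[Weak periodic points]\label{prop:gap}
Suppose that \(h>0\), and put \(\chi=h/12\). There is \(\eta>0\) such
that the number of \(p\in\Fix_\R(f^n)\) for which \(Df^n(p)\) has
spectral radius at most \(e^{\chi n}\), counted with multiplicity, is
\(O(e^{(h-\eta)n})\).
\end{proposition}

\begin{proof}
Let \(p\) be such a point. Choose a complex eigenvector \(\xi\) of
\(Df^n(p)\) for an eigenvalue of largest modulus, and put
\(\xi_l=Df^l(p)\xi\). Then
\[
 |b|^n\leqs|b|^{n/2}\leqs\|\xi_n\|/\|\xi_0\|\leqs e^{\chi n}.
\]
As in \cite[Lemma~3.1]{LT}, we move the origin of the orbit to an
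index in \([0,n)\) that maximizes \(|b|^l/\|\xi_l\|\). This costs a
factor of at most \(n\) in the count, and it gives
\begin{equation}\label{eq:normal}
 |b|^l\|\xi_0\|\leqs\|\xi_l\|\qquad(0\leqs l\leqs n).
\end{equation}

\emph{(1) An interval without expansion.}
We claim that there is an interval \([k,k+m]\subset[0,n]\), with
\(m\geqs\theta n\) and \(\theta>0\) depending only on \(f\), such that
\begin{equation}\label{eq:flat}
 \|\xi_{l'}\|\leqs e^{3\chi m}\|\xi_l\|
 \qquad(k\leqs l\leqs l'\leqs k+m).
\end{equation}
The function \(\log\|\xi_l\|\) is \(L\)-Lipschitz, and its mean slope
on \([0,n]\) is at most \(\chi\). Suppose that \eqref{eq:flat} fails
on an interval of length \(m\) and mean slope \(u\leqs\chi\). Remove
the offending subinterval. One of the two remaining intervals, of
length \(m'\), then has increment at most \(um'-\chi m\). Its mean
slope is at most \(u-\chi\), and \(m'\geqs\chi m/(L+\chi)\). Slopes
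are at least \(-L\), so this process stops after at most \(2+L/\chi\)
steps. This proves the claim.

Let \(v_l=Df^l(p)v\). By \eqref{eq:normal}, the component of \(v_l\)
orthogonal to \(\xi_l\) has norm at most \(\|v_0\|\). At each step it
adds at most \(\Lambda\|v_0\|\) to the component along \(\xi\). Hence
\eqref{eq:flat} gives
\begin{equation}\label{eq:extend}
 \|v\|_{p,k+m}\leqs\Theta\|v\|_{p,k},\qquad \Theta=Cne^{3\chi m}.
\end{equation}

\emph{(2) Counting.}
Fix \(k\), \(m\) and \(\eps>0\). Take \(r_0\) so small that (Y) holds
in \(\R^2\), and that each \((n,r_0)\)-cell contains at most
\(e^{\eps n}\) fixed points of \(f^n\) with multiplicity. The latter
is possible by Theorem~\ref{thm:local}. Cover \(K\) by
\(Me^{(h+\eps)k}\) \((k,r_0)\)-cells. By (Y), the periodic points in
each of them lie in \(Me^{7\eps n}\Theta^2\) cells of length \(k\) and
diameter \(e^{-3\eps n}/\Theta\). By Lemma~\ref{lem:cover}(2), the
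points of such a cell that satisfy \eqref{eq:extend} lie in \(M\)
\((k+m,r_0)\)-cells. The remaining times are covered by
\(Me^{(h+\eps)(n-k-m)}\) cells of diameter \(r_0\).

Summing over \(k\) and \(m\), we bound the total count by
\[
 \exp\bigl(hn-(h-6\chi)\theta n+10\eps n\bigr).
\]
Since \(h-6\chi=h/2\), it suffices to take \(\eps\) small.
\end{proof}

\subsection{Transfer to the sphere}

A similar reduction for dissipative quadratic maps appears in
\cite[\S15.1]{CPT}.

\begin{lemma}[Extension]\label{lem:sphere}
There is a \(C^\infty\) diffeomorphism \(\hat f\) of
\(S^2=\R^2\cup\{\infty\}\) that agrees with \(f\) near \(K\) and has
at most three recurrent points outside \(K\), all of them periodic.
\end{lemma}

\begin{proof}
Choose \(T\) so large that all the coordinates \(y_j\) of orbits in
\(K\) lie in \((-T,T)\), and that \(|p_j(x)|>(1+|b_j|)(T+2)\) for
\(|x|\geqs T\). Let \(c:\R\to(-T-1,T+1)\) be smooth, with \(c'>0\) and
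\(c(x)=x\) on \([-T,T]\). Require also that \(c'\) be very small for
\(|x|\geqs T+2\). Put
\[
 \hat f_j(x,y)=(p_j(c(x))-b_jy,\;c(x)),\qquad
 D=[-T',T']\times[-T-2,T+2].
\]
For large \(T'\), each \(\hat f_j\) embeds \(D\) in its interior. It
agrees with \(f_j\) where \(|x|\leqs T\). It maps
\(D\cap\{|x|\geqs T\}\) into the two rectangles forming
\(D\cap\{|x|\geqs T+2\}\). On these rectangles it contracts the norm
\(\max\{|\dot x|,2\max_j|b_j|\,|\dot y|\}\). The composition
\(\hat f=\hat f_\nu\circ\cdots\circ\hat f_1\) therefore has at most two
recurrent points in \(D\setminus K\), and they are periodic.

Choose a smooth closed disk \(D_0\subset D\) containing \(\hat f(D)\)
in its interior. By the disk theorem \cite{Palais}, \(\hat f|_{D_0}\)
extends to a diffeomorphism of \(S^2\) whose inverse contracts the
complementary disk to a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
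Corollary~\ref{cor:compact}, applied to \(K\), gives the upper bound
in \eqref{eq:rate}. This settles the case \(h=0\).

Suppose that \(h>0\), and put \(\chi=h/12\). The map \(\hat f\) has
entropy \(h\) and the same maximal measures as \(f|K\). Apply
\eqref{eq:LT} to \(\hat f\), and discard at most three points. We find
that \eqref{eq:LT} counts the points of \(\Fix_\R(f^n)\) with both
exponents outside \([-\chi,\chi]\). These points have multiplicity
one. Since \(|b|\leqs1\), they include every point at which the
spectral radius of \(Df^n\) exceeds \(e^{\chi n}\).
Proposition~\ref{prop:gap} bounds all the other points, with their
multiplicities. This proves \eqref{eq:main}, and hence the lower
bound in \eqref{eq:rate}.
\end{proof}

\section{Dynamical zeta functions}\label{sec:zeta}

\begin{proof}[Proof of Theorem~\ref{thm:zeta}]
The case \(h=0\) follows from \eqref{eq:rate}. For \(h>0\), we argue
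as in \cite[\S6.3]{LT}. Let \(c_n\) be the error term in
\eqref{eq:main}. Then \(G(z)=\sum_{n\geqs1}c_nz^n/n\) is holomorphic
on \(|z|<e^{-h+\eta}\). For \(|z|<e^{-h}\), the main term contributes
\[
 \sum_{i=1}^I\sum_{k\geqs1}\frac{(e^hz)^{k\ell_i}}k
 =-\sum_{i=1}^I\log(1-e^{h\ell_i}z^{\ell_i})
\]
to \(\log\zeta_f(z)\). Exponentiating gives the stated formula. Its
numerator has no zeros, and each of the \(I\) factors in its
denominator has a simple zero at \(e^{-h}\).
\end{proof}

\end{document}
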